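\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\tW}{\widetilde{\mathbb{W}}}
\newcommand{\av}{\overline{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Critical behaviour of the planar Gaussian Free Field with disordered pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be the discrete Gaussian Free Field on a large square of $\mathbb{Z}^2$. Each site $x$ with $|\phi_x|\le1$ receives the energy $\beta\omega_x-\lambda(\beta)+h$, where the $\omega_x$ are i.i.d.\ with log-Laplace transform $\lambda$. Lacoin showed that for small $h>0$ the quenched free energy $F(\beta,h)$ lies between $\exp(-h^{-20})$ and $\exp(-|\log h|^{3/2})$. We prove that $-\log F(\beta,h)$ has the exact order $1/(h\log(1/h))$. We first estimate the sizes of the clusters of contacts, by cutting the spectrum of the laplacian into bands and comparing the field with a branching random walk. We then show that the disorder acts as a wall for the large clusters, and we compute the cost of this wall up to a constant factor.
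\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting and main results}

A basic question about disordered systems is how impurities change a phase transition. We study it for a two-dimensional interface attracted by a random substrate. Let $\Lambda_N=\{0,\dots,N\}^2$. Let $\phi$ be the Gaussian Free Field on $\Lambda_N$: it vanishes on the boundary and has density proportional to $\exp(-\frac12\sum(\phi_x-\phi_y)^2)$, the sum being over edges. Its law is denoted by $\bP$. A site $x$ is a \textbf{contact} if $\delta_x:=\one\{|\phi_x|\le1\}$ equals one.

Let $(\omega_x)$ be i.i.d., centered and non-constant, with law $\PP$. We fix $\beta>0$ and assume that $\lambda(t)=\log\EE e^{t\omega_0}$ is finite on $[-\beta_0,2\beta]$ for some $\beta_0>0$. The partition function and the \textbf{free energy} are
\[
Z_N=\bE\exp\Big(\sum_{x\text{ interior}}(\beta\omega_x-\lambda(\beta)+h)\delta_x\Big),\qquad F(\beta,h)=\lim_{N\to\infty}N^{-2}\,\EE\log Z_N .
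\]
The limit exists, is convex in $h$ and vanishes for $h\le0$ (see \cite{CM} and Section 2 of \cite{La}). Our result gives its behaviour on the other side of this point.

\begin{thm}\label{main}
There are $c,C,h_0>0$, depending only on $\beta$ and on the law of $\omega_0$, such that for $0<h<h_0$,
\[
\exp\Big(-\frac{C}{h\log(1/h)}\Big)\le F(\beta,h)\le\exp\Big(-\frac{c}{h\log(1/h)}\Big).
\]
\end{thm}

The one-sided derivatives of $F$ in $h$ measure the density of contacts. By convexity they lie between $F(\beta,h)/h$ and $F(\beta,2h)/h$, so they obey the same bounds with other constants.

Without disorder, the free energy is of order $h/\sqrt{\log(1/h)}$. In dimension three and higher, Giacomin and Lacoin \cite{GL} showed that gaussian disorder turns a first order transition into a quadratic one. In the plane, the best published bounds that we know of are the following.

\begin{thm}[Lacoin \cite{La}]\label{lac}
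For $h>0$ small enough, $\exp(-h^{-20})\le F(\beta,h)\le\exp(-|\log h|^{3/2})$.
\end{thm}

In the remark following this theorem, Lacoin predicts that $-\log F=h^{-1+o(1)}$, and notes that he knows no way to improve the upper bound significantly. Theorem \ref{main} confirms the prediction and \textbf{identifies the correction to the power $h^{-1}$}. We do not prove that $h\log(1/h)\log F$ converges.

Section \ref{s_cl} contains three estimates on the contacts of the free field. Section \ref{s_fe} deduces Theorem \ref{main} from them and from three lemmas on measures of small entropy, which are proved in Section \ref{s_ent}. Elementary gaussian and brownian computations are collected in the appendix.

\subsection{Comparison with the hard wall problem}

The probability that a planar free field avoids a wall was estimated by Bolthausen, Deuschel and Giacomin \cite{BDG} using the Markov property; see \cite{FLW} for the second order. Rivera \cite{Ri} treated a spectral cut-off of the field, which lacks this property. He replaced it by \textbf{a decomposition obtained by splitting the spectrum}, combined with \textbf{the gaussian comparison method} of \cite{DRZ}. Given the low frequencies, which are almost flat, the high frequencies create spikes which are too costly to suppress. This idea drives the present paper.

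Here is the heuristic picture. Suppose that the density of contacts is $e^{-K}$. A cluster of many more than $K$ contacts draws its average weight from environments which are too rare to be found, so such clusters are in effect forbidden. The near-extreme points of a log-correlated field form clusters, and sizes in $dk$ occur with intensity $dk/k^2$ (see \cite{DZ} for the clustering, and \cite{CHL,MRR} for the sizes in branching brownian motion). Removing the clusters larger than $K$ thus costs $1/K$, while the others bring $h\log K$. The two terms balance when $K\log K$ is of order $1/h$.

To make this precise we need every estimate up to a constant factor, and for every measure of small entropy. The main steps are listed below.

\begin{center}
\begin{tabular}{|p{3.3cm}|p{4.2cm}|p{5.3cm}|}
\hline
\textbf{Step}&\textbf{Hard wall \cite{Ri}}&\textbf{Disordered pinning}\\\hline
Obstacle&given&multiscale test on the disorder\\\hline
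Spikes&comparison for the maximum&two-sided comparison for the number of contacts\\\hline
Flatness of the low frequencies&Sobolev inequality&Sobolev inequality, relative to the density of contacts\\\hline
Lower bound&shift of the field&shift, mass and second moment\\\hline
Upper bound&two scales&three scales and a Harnack inequality\\\hline
\end{tabular}
\end{center}

Several other tools are borrowed. Penalizing rare environments comes from \cite{DGLT}. It was used for this model in \cite{La}, as were massive boundary conditions and the second moment method. Finite range decompositions by polynomials of the laplacian are due to \cite{Ba}. We represent entropy by a drift, following F\"ollmer \cite{Fo}, with the scale as time, as in \cite{BG}. Truncating moments by barriers goes back to Bramson \cite{Br}.

\subsection{The cut-off fields}\label{s_def}

Let $\Lambda$ be a square whose side is a power of two, let $J$ be an integer and let $m\in\{0,2^{-J}\}$. Let $A=-\Delta+m^2$, with Dirichlet conditions on $\Lambda$. For $\mu=9\sin^2\vartheta\in(0,9)$, an interval containing the spectrum of $A$, put
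\[
P_j(\mu)=\prod_{0\le l<j}\cos^8(2^l\vartheta),\qquad C_l=2\pi\frac{P_l-P_{l+1}}{\mu}\quad(l<J),\qquad C_J=2\pi\frac{P_J}{\mu}.
\]
Let $\zeta_0,\dots,\zeta_J$ be independent centered gaussian fields with covariances $C_l(A)$. The \textbf{cut-off field} $X_j=\sum_{l\ge j}\zeta_l$ essentially keeps the eigenvalues below $4^{-j}$. Let $\cF_j$ be generated by the $\zeta_l$ with $l\ge j$. The field $X_0$ has covariance $2\pi A^{-1}$. If $m=0$ we take $X_0=\sqrt{2\pi}\,\phi$. Heights are always measured in these units, so that contacts are the sites of height in $[-\kappa,\kappa]$, where $\kappa=\sqrt{2\pi}$.

The \textbf{bulk} is the union of the dyadic squares of side $2^J$ at distance at least $2^{J+4}$ from $\partial\Lambda$. A \textbf{$j$-block} is a dyadic square of side $2^{j-c_0}$ in the bulk. Here $c_0$ is a constant fixed in Lemma \ref{up}, and blocks are single sites if $j\le c_0$. For a $j$-block $B$ we set $\|g\|_B=2^j\max_B|\nabla g|$, which bounds the oscillation of $g$ on $B$. We say that $B$ is \textbf{$T$-flat} if $\|X_j\|_B\le T$.

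\begin{lm}\label{facts}
The following statements hold in the bulk.
\begin{enumerate}
\item For $l<J$, the variance $\sigma_l^2$ of $\zeta_l(x)$ does not depend on $x$ and lies in $[c,C]$. Values of $\zeta_l$ at distance at least $2^{l+3}$ are independent. Moreover $s_j:=\sum_{l<j}\sigma_l^2=j\log2+O(1)$.
\item If $|x-x'|_1\le2^k$ and $i,k\le j\le J$, the covariance of $X_i-X_j$ at $x,x'$ is at least $s_j-s_{\max(i,k)}-C$.
\item If $B$ is a $j$-block and $j\le l\le J$, then $\bE\exp(c4^{l-j}\|\zeta_l\|_B^2)\le2$.
\item If $m=2^{-J}$, then $\zeta_J(x)$ has variance at most $C$.
\end{enumerate}
\end{lm}

As $j$ decreases, $X_j(x)$ moves like a brownian motion in the time $s_j$. We write $\W=\W_{s,y}$ for the law of a brownian motion $\sB$ started from $y$ at time $s$ and \textbf{run towards smaller times}. Put $t_u=\sB_u-2u$, and let $\tW$ be the law under which $t$ is a brownian motion. If $\Phi\ge0$ depends on the path down to a stopping time $\tau$, the Cameron--Martin formula reads
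\begin{equation}\label{tilt}
e^{2s}\,\W[\Phi]=e^{-2t_s}\,\tW[e^{2\tau+2t_\tau}\Phi].
\end{equation}
The transition density of brownian motion killed at zero is denoted by $q_\tau(d,d')$.

Throughout, $K$ is a large integer and $\ell=\log K$. The constants $c,C$ change from line to line and never depend on $K$, $N$ or $h$.

\section{Clusters of contacts}\label{s_cl}

No disorder appears in this section. We compare the field with a tree from both sides, and apply the comparison three times.

\subsection{Comparison with a tree}

The two lemmas below have the same leading term. This will allow us to subtract one from the other.

\begin{lm}\label{up}
Let $i+c_0\le j\le j'\le J$. Let $S$ be a subset of a $j$-block, let $y:S\to\mathbb{R}$, and let $f\ge0$ be non-increasing. Under $\W=\W_{s_{j'},0}$, consider a rule which either stops at a time $\tau\in[s_{i+c_0},s_j]$ or never stops. If $i=0$ we allow $\tau\in[0,s_j]$. Then for every $\Theta>0$,
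\begin{multline*}
\bE\min\Big(\Theta,\sum_{x\in S}f\big(y(x)+X_i(x)-X_{j'}(x)\big)\Big)\\
\le\sum_{x\in S}\W[f(y(x)+\sB_{s_i});\text{no stop}]+C\Theta4^j\,\W[e^{-2\tau};\text{stop}].
\end{multline*}
\end{lm}

\begin{proof}
Attach to each $x\in S$ a brownian path on $[s_i,s_{j'}]$. On $[s_l,s_{l+1}]$, two sites have the same increments if $l\ge i+c_0$ and they share an $l$-block, and independent increments otherwise. The endpoints have the same variance as $X_i-X_{j'}$. If $k$ is the least index for which $x\ne x'$ share a $k$-block, their covariance is $s_{j'}-s_{\max(k,i+c_0)}$. By Lemma \ref{facts}, we can fix $c_0$ so that this is at most the covariance of $X_i-X_{j'}$.

We use Kahane's form of Slepian's lemma (\cite{LT}, Theorem 3.11): if $\partial_x\partial_{x'}\Psi\le0$ for $x\neq x'$, then increasing the covariances of a gaussian vector, at fixed variances, decreases the mean of $\Psi$. After smoothing, this applies to the minimum above, so we may replace the field by the endpoints of the paths.

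Bound the minimum by $\Theta$ if some path is stopped, and by the sum otherwise. Down to time $s_l$ there are at most $4^{j-l}\le C4^je^{-2s_{l+1}}$ distinct paths. A union bound concludes the proof.
\end{proof}

For the second lemma, fix $i\le j\le J$, a bounded function $f\ge0$, and the event $\cG$ that $\sB$ stays above a given curve during $[s_i,s_j]$. Under $\W_{s_j,y}$, let $M_l$ be the conditional mean of $f(\sB_{s_i})\one_\cG$ given the path down to $s_l$. Put
\[
w(y)=\W_{s_j,y}[M_i],\qquad \varsigma(y)=\sum_{l=i}^j4^l\,\W_{s_j,y}[M_l^2].
\]

\begin{lm}\label{low}
For $\theta>0$ there is a function $v\ge\max(0,\theta w-C\theta^2\varsigma)$ with the following properties. Let $S$ be a subset of the bulk, let $y:S\to\mathbb{R}$, and let $k=\sum_Sf(y+X_i-X_j)$. Then
\[
\bE e^{-\theta k}\le\exp\Big(-\sum_{x\in S}v(y(x))\Big).
\]
If $S$ is a $j$-block, then $\bE[1-e^{-\theta k}]\ge\sum_{x\in S}(\theta w-C\theta^2\varsigma)(y(x))$. If $f$ is even and non-increasing on $\mathbb{R}_+$, both bounds remain true when $y(x)$ is replaced on the right by any $y'(x)\ge|y(x)|$.
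\end{lm}

\begin{proof}
Let $\chi_l=4^{l+3}$ and let $\xi$ be a standard gaussian. Define $v_i=\theta f$ and
\[
v_{l+1}(y)=-\chi_l^{-1}\log E\exp\big(-\chi_lv_l(y+\sigma_l\xi)\big).
\]
The values of $\zeta_l$ are independent within each of the $\chi_l$ residue classes modulo $2^{l+3}$. Integrating $\zeta_i,\zeta_{i+1},\dots$ in turn, with H\"older's inequality over these classes, gives the first bound with $v=v_j$. The recursion preserves the property of being even and non-increasing on $\mathbb{R}_+$, which gives the last assertion.

Let $w_l$ and $e_l$ be the values of $w$ and of $\frac{\theta^2}2\sum_{l'<l}\chi_{l'}\W[M_{l'}^2]$ for a motion started at time $s_l$. We claim that $v_l\ge\theta w_l-e_l$. This is clear for $l=i$. Start the motion at $s_{l+1}$, and let $Y$ equal $\min(v_l,\theta w_l)(\sB_{s_l})$ if the path has stayed above the curve, and zero otherwise. Then
\[
v_{l+1}\ge-\chi_l^{-1}\log\W[e^{-\chi_lY}]\ge\W[Y]-\tfrac12\chi_l\W[Y^2]\ge\theta w_{l+1}-e_{l+1}.
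\]
Finally, if $S$ is a $j$-block, use $1-e^{-V}\ge V-V^2/2$ with $V=\sum_S\min(v,\theta w)$. We have $V^2\le4^j\theta^2\sum_Sw^2$, which is covered by the term $l=j$ of $\varsigma$.
\end{proof}

To estimate $\varsigma$ we set $U_l=e^{2s_l}M_l$. For a motion started at time $s$, formula \eqref{tilt} gives
\begin{equation}\label{sec}
e^{2s}4^l\,\W[M_l^2]\le Ce^{-2t_s}\,\tW[e^{2t_{s_l}}U_l^2].
\end{equation}

\subsection{Many contacts in small clusters}

Let $J$ be a multiple of $10$ with $K\le J\le K^2$. Let $R=2^J$ and $m=1/R$. Let $\Lambda$ have side $L=\sqrt MR$, where $\sqrt M$ is the power of two in $[\ell,2\ell)$. We consider the field $u+X_0$, where
\begin{equation}\label{defu}
u=2s_J-\tfrac12\log K-\tfrac34\log J+a .
\end{equation}
A site is \textbf{low} if its height is at most $\kappa$.

\begin{prop}\label{massive}
There is $c_1>0$ such that, for every $\eps>0$, one can choose $a$ and $c_2>0$ so that the following holds for large $K$.
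\begin{enumerate}
\item In any given $J$-block, with probability at least $1-\eps$, every $J/2$-block contains at most $2K$ low sites.
\item With probability at least $1-2e^{-c_1M}$, the central square of side $L/4$ contains at least $c_2K\ell M$ contacts.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of the first statement]
Put $j=J/2$ and $j'=3J/5$. Let $k$ be the number of low sites in a $j$-block $B$, and let $t=\min_B(u+X_{j'})-2s_{j'}$. We first show that
\begin{equation}\label{g1}
\bP(k>2K\mid\cF_{j'})\le\frac{C}{KJ}\,4^{j-j'}e^{-2t}.
\end{equation}
By monotonicity we may assume that $u+X_{j'}$ is constant on $B$. Let
\[
b(s)=\tfrac12\log(K/\ell)+\tfrac34\log(s+\ell^2),\qquad d_l=t_{s_l}+b(s_l).
\]
Stop at the first time $\tau\le s_j$ at which $t_\tau\le-b(\tau)$, and let $\cG$ be the event that there is no stop. We have
\[
K\one\{k>2K\}\le\min(k,2K)-K(1-e^{-k/K}).
\]
Take $i=0$ and $f=\one_{(-\infty,\kappa]}$. Apply Lemma \ref{up} to the first term, and Lemma \ref{low}, given $\cF_j$, to the second. The leading terms cancel, and the probability in \eqref{g1} is at most
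\begin{equation}\label{g2}
C4^j\Big(\W[e^{-2\tau};\text{stop}]+K^{-2}\sum_{l\le j}4^l\,\W[M_l^2]\Big).
\end{equation}
Since $b$ is increasing, \eqref{tilt} and Lemma \ref{bm}(3) give $U_l\le CKe^{-3d_l/2}$. A path which is alive at time $s_l$ stops before $s_{l-1}$ with $\tW$-probability at most $Ce^{-d_l}$. Under $\tW$, the density of $t_{s_j}$ is at most $C/\sqrt J$. By \eqref{tilt} and \eqref{sec}, the quantity \eqref{g2} is therefore at most
\[
C4^{j-j'}e^{-2t}\Big(\frac{e^{-2b(s_j)}}{\sqrt J}+\sum_{l\le j}e^{-2b(s_l)}\,\tW[e^{-d_l};\text{alive at }s_l]\Big).
\]
Reversing time and using Lemma \ref{bm}(4), the last expectation is at most $C(J(1+j-l))^{-1/2}$. Since $e^{-2b(s)}=K^{-1}\ell(s+\ell^2)^{-3/2}$, the bracket is at most $C/(KJ)$. This proves \eqref{g1}.

Now fix a $J$-block. By Lemma \ref{facts}, except with a probability which is small when $a$ and $K$ are large, we have $X_J\ge-a/2$ on it, and $X_{j'}$ oscillates by at most one on each of its $j$-blocks. On this event the sum of the bounds \eqref{g1} is at most
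\[
\Sigma=\frac C{KJ}\sum_x\exp\Big(2s_{j'}-2\big(u-a/2+X_{j'}(x)-X_J(x)\big)\Big),
\]
where $x$ ranges over the $J$-block. Apply Lemma \ref{up} to $\Sigma$ with $\Theta=1$, stopping when $t$ has dropped by $a$ from its initial value. By \eqref{tilt} and \eqref{defu},
\[
\bE\min(1,\Sigma)\le\frac{C}{KJ}\cdot KJ^{3/2}e^{-a}\cdot\frac a{\sqrt J}+Ce^{-2a}.
\]
This is small for large $a$.
\end{proof}

\begin{proof}[Proof of the second statement]
The covariance of $X_J$ has norm at most $2\pi R^2$ and trace at most $CL^2$. Thus $\log\bE\exp(\sum_\Lambda X_J^2/8\pi R^2)\le CM$. Hence there is an absolute constant $a_1$ such that, with probability at least $1-e^{-M}$, half of the sites of the central square satisfy $|X_J|\le a_1$.

We apply Lemma \ref{low} with $i=0$, $j=J$ and $f=\one_{[-\kappa,\kappa]}$, at the height $y=u+a_1$. Put
\[
a'=1-(y-2s_J),\qquad \rho=e^{2a'}\ell J^{-3/2}=e^{2-2a_1-2a}K\ell .
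\]
Let $\cG$ be the event that $t\ge-a'$ on $[s_{J/2},s_J]$ and $t\ge-\ell/4$ on $[0,s_{J/2}]$. Restricting $t_{s_{J/2}}$ to $[\sqrt J,2\sqrt J]$ and using Lemma \ref{bm}(1), we get
\[
R^2w(y)\ge ce^{2a'}\cdot\sqrt J\cdot J^{-1}\cdot\ell J^{-1}=c\rho .
\]
For $l\ge J/2$, Lemma \ref{bm}(3) gives $U_l\le C\rho e^{-3d/2}$, where $d=t_{s_l}+a'$. By \eqref{sec} and Lemma \ref{bm}(2), these indices contribute at most $C\rho^2$ to $R^2\varsigma(y)$.

For $l<J/2$ we have $U_l\le CK^{1/2}\ell(s_l+\ell^2)^{-3/2}e^{-3d/2}$, where now $d=t_{s_l}+\ell/4$. The density of the surviving paths at this point is at most $C(d+\ell)J^{-3/2}$. These indices contribute at most $C\rho K^{1/2}\le\rho^2$.

With $\theta=c/\rho$ we obtain $R^2v(y)\ge c$, where the constants do not depend on $a$. On the above event, the number $k$ of contacts in the central square thus satisfies $\bE[e^{-\theta k}\mid\cF_J]\le e^{-cM}$. Markov's inequality concludes the proof.
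\end{proof}

\subsection{Large clusters}\label{s_large}

Until the end of Section \ref{s_cl} we take $m=0$ and $J=2K$. Put
\[
j_*=\lfloor\sqrt\ell\rfloor,\qquad s_*=s_{j_*},\qquad j_0=\lceil\ell^2\rceil,\qquad a_0=\tfrac12\log(K\ell^2).
\]
Instead of the contacts, we count a truncation of their conditional mean:
\[
f(y)=s_*^{-1/2}e^{-y^2/2s_*}\one\{|y|\le2s_*+\sqrt{s_*}\},\qquad k_B=\sum_{x\in B}f(X_{j_*}(x)).
\]
We also write $t_j(x)=|X_j(x)|-2s_j$, and $t_B=\min_Bt_j$ for a $j$-block $B$.

\begin{prop}\label{kill}
For each $T$ there is $c(T)>0$ such that, for large $K$ and $j_0\le j\le2j_0$, every $T$-flat $j$-block with $t_B\le\ell$ satisfies
\[
\bP(k_B>K\mid\cF_j)\ge c(T)\min\big(1,e^{-2(t_B+a_0)}\big).
\]
\end{prop}

\begin{proof}
Let $d=(t_B+a_0)_+$ and $y'(x)=\max(|X_j(x)|,2s_j-a_0)$. Then $d\le y'(x)-2s_j+a_0\le d+T$. Let $w^a$ be the function $w$ of Lemma \ref{low}, for $i=j_*$ and the barrier $t=-a$. By \eqref{tilt},
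\[
w^a(2s_j+t)=e^{-2s_j-2t}\int q_{s_j-s_*}(t+a,z+a)\,\nu(z)\,dz,\qquad \nu(z)=e^{2s_*+2z}f(2s_*+z).
\]
The function $\nu$ is a truncated gaussian density, with mass of order one and support in $|z|\le5\sqrt\ell$. The time $s_j-s_*$ is of order $\ell^2$. By the formula in Lemma \ref{bm}(1), the derivative of the integral in $a$ is at least $c\ell^{-2}$ in the range considered. Hence, for a fixed $D\ge1$ and large $K$,
\begin{equation}\label{k1}
\sum_{x\in B}(w^{a_0+D}-w^{a_0})(y'(x))\ge ce^{-2T}DKe^{-2d}.
\end{equation}
For the barrier $a_0+D$, Lemma \ref{bm}(3) gives $U_l\le Ce^{2D}Ke^{-3d_l/2}$, where $d_l$ is the distance to that barrier. Lemma \ref{low}, together with \eqref{sec} and Lemma \ref{bm}(2), yields
\begin{equation}\label{k2}
\bE[1-e^{-\theta k_B}\mid\cF_j]\ge\theta\sum_{x\in B}w^{a_0+D}(y'(x))-C\theta^2e^{2D}K^2e^{-2d}.
\end{equation}
We claim that
\begin{equation}\label{k3}
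\bE[\min(k_B,K)\mid\cF_j]\le\sum_{x\in B}w^{a_0}(y'(x))+CKe^{-2d}.
\end{equation}
This is trivial if $d=0$. Otherwise $X_j$ has constant sign on $B$, and we may assume that $X_j=y'$. Apply Lemma \ref{up} to $f^+(y)=f(y_+)\ge f(y)$, stopping when the path started from $\min_By'$ reaches the barrier $t=-a_0$. By \eqref{tilt}, the stopped term is at most $CKe^{-2d}$.

The other term exceeds $\sum w^{a_0}(y')$ for two reasons. First, replacing $f$ by $f^+$ increases $\nu$ by at most $e^{-2s_*}$. Second, the barrier is not monitored during a final time of order one, but crossing it then and ending in the support of $\nu$ requires a displacement of at least $\ell/3$. By \eqref{tilt}, the excess is at most $Ce^{-2t_B}\ell^{-2}=CKe^{-2d}$. This proves \eqref{k3}.

Finally, $\one\{k>K\}\ge1-e^{-\theta k}-\theta\min(k,K)$. Combining \eqref{k1}, \eqref{k2} and \eqref{k3},
\[
\bP(k_B>K\mid\cF_j)\ge\theta Ke^{-2d}\big(ce^{-2T}D-C-C\theta Ke^{2D}\big).
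\]
Take $\theta=e^{-2D}/K$ and $D$ large.
\end{proof}

\subsection{Detectable clusters}\label{s_info}

We now define a quantity $I$ which measures how easily a set of contacts could be located from its effect on the disorder. Fix a large integer $i$ and put $r=2^i$. A dyadic square of side $r$ is \textbf{dense} if it contains at least $r^{3/2}$ contacts.

Define $g_0$ and $g_1$ by $2^{g_0}\in[i^2,2i^2)$ and $2^{g_1}\in[\ell^{1/4},2\ell^{1/4})$. For $g_0\le g\le g_1$, the squares of \textbf{generation} $g$ are the dyadic squares of side $r2^{2^g}$. The children of such a square are its squares of generation $g-1$, or its squares of side $r$ if $g=g_0$. Put $\gamma_g=2^{g+1}$ for $g<g_1$, and $\gamma_{g_1}=4j_0$. On squares of side $r$, let $I$ be the indicator of being dense. On a square of generation $g$, let
\begin{equation}\label{rec}
I=\Big(\sum_{\text{children}}I-\gamma_g\Big)_+ .
\end{equation}
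If $B$ is a union of squares of generation $g_1$, we write $I(B)$ for the sum of their values. A fixed fraction of the contacts survives all these deductions.

\begin{prop}\label{info}
If $i$ is large enough, there is $C_0=C_0(i)$ such that, for large $K$, every $\ell^2$-flat $j_*$-block satisfies $k_B\le C_0\,\bE[I(B)\mid\cF_{j_*}]$.
\end{prop}

\begin{proof}
We work given $\cF_{j_*}$, inside one square of generation $g_1$. There $X_{j_*}$ oscillates by at most one. By symmetry, and since $f$ vanishes otherwise, we may assume that it takes a value $y\in[0,2s_*+\sqrt{s_*}]$. Put $\sigma^2=s_*-s_i$ and $\pi_0=\sigma^{-1}e^{-y^2/2\sigma^2}$. On the square we have $f(X_{j_*})\le C(i)\pi_0$. Unless indicated, the constants below do not depend on $i$.

Choose one site in each square of side $r$, and call it \textbf{marked} if $|X_i|\le1$ there. This has probability of order $\pi_0$. Given that $x$ is marked, for $x'$ in the same square, $X_i(x')-X_i(x)$ has bounded mean and variance. So $x'$ is a contact with conditional probability at least $c/\sqrt i$. The square is then dense with conditional probability at least $c/\sqrt i-r^{-1/2}\ge c'/\sqrt i$.

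Let $n_V$ be the number of marked sites in a square $V$ of generation $g$, and let $\Delta=2^g$. We will show that
\begin{equation}\label{poor}
\bE\min(n_V,\Delta^9)\le C\Delta^{-1/3}4^\Delta\pi_0 .
\end{equation}
This suffices. Indeed, $I$ decreases if we only keep the dense squares whose chosen site is marked. The amount lost in $V$ through \eqref{rec} is then at most $\min(n_V,\gamma_g)$, and $\gamma_g\le\Delta^9$. The mean of $I$ per square of side $r$ is thus at least $\pi_0(c'i^{-1/2}-Ci^{-2/3})$, and the bracket is positive for large $i$.

To prove \eqref{poor}, fix a large absolute constant $D$. Suppose first that $y\le\sigma^2/D$, and fix $x_0\in V$. Given that $x\in V$ is marked, $X_i(x_0)$ has mean and variance at most $C\Delta$, so $|X_i(x_0)|>D\Delta$ has conditional probability at most $e^{-\Delta}$. Also $\bP(|X_i(x_0)|\le D\Delta)\le C\Delta e^\Delta\pi_0$. Therefore
\[
\bP(n_V\ge1)\le C\big(\Delta e^\Delta+4^\Delta e^{-\Delta}\big)\pi_0,
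\]
which implies \eqref{poor}.

Suppose now that $y>\sigma^2/D$. Start $\sB$ from $y-1$ at time $s_*$, so that $\W(\sB_{s_i}\le1)\le C\pi_0$. Apply Lemma \ref{up} to $\one_{(-\infty,1]}$, with $j=i+\Delta+c_0$. Let $a=10\log\Delta$, and stop at the first time $\tau\in[s_i+a,s_j]$ at which $\sB_\tau\le2(\tau-s_i)-a$. After a stop, the event $\sB_{s_i}\le1$ has probability at least $c\Delta^{-1/2}e^{a}e^{-2(\tau-s_i)}$. The stopped term is therefore at most $C\Delta^{9+1/2}e^{-a}4^\Delta\pi_0$.

For the other term, condition on $\sB_{s_i}=z\le1$. The probability of no stop is largest for $z=1$. Seen from time $s_i$, the path is then a bridge of slope at most $2+2/\sqrt{s_*}$. Since $\Delta\le C\sqrt{s_*}$, the excess slope contributes $O(1)$ up to time $s_j$. On that interval the centered bridge has a bounded density with respect to brownian motion. By Lemma \ref{bm}(1), the probability of no stop is at most $Ca/\sqrt\Delta$. This proves \eqref{poor}.
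\end{proof}

\section{The free energy}\label{s_fe}

Theorem \ref{main} follows from Propositions \ref{lb} and \ref{ub} below, by choosing $K$ to be a suitable constant times $1/(h\log(1/h))$. We let $N\to\infty$ along powers of two.

\subsection{The lower bound}

\begin{prop}\label{lb}
There is $C$ such that, if $K$ is large and $hK\ell\ge C$, then $F(\beta,h)\ge e^{-CK}$.
\end{prop}

We lift the field until it has no contacts, and then lower it at the center of large boxes. Let $J=10C_1K$, where the integer $C_1$ is fixed below. Let $R$, $L$, $M$ and $u$ be as in Proposition \ref{massive}, and put $u_0=2\log L+\ell$.

In a box of side $L$, let $\square_0\supset\square_1\supset\square_2$ be the central squares of sides $3L/4$, $L/2$ and $L/4$. Given boundary values, let $\mathfrak h$ be their harmonic extension. Let $\bP^{\mathfrak h}$ be the law of the massless field with these boundary values, and let $Z^{\mathfrak h}$ be the partition function of the box. We call $\mathfrak h$ \textbf{good} if $|\mathfrak h-u_0|+L|\nabla\mathfrak h|\le\ell$ on $\square_0$ and the $\bP^{\mathfrak h}$-mean number of low sites is at most $1/4$.

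\begin{lm}\label{box}
For large $K$ and good $\mathfrak h$, we have $\log Z^{\mathfrak h}\ge chK\ell M-CM$ with $\PP$-probability at least $1/2$.
\end{lm}

\begin{proof}[Proof of Proposition \ref{lb}]
Tile $\Lambda_N$ with boxes of side $L$. Let $Q_0$ be the law of the Dirichlet field of mass $1/L$, raised by $u_0$ at interior sites. Diagonalizing the laplacian shows that the relative entropy of $Q_0$ with respect to $\bP$ is at most $CN^2/L^2+O(N)$. Draw the values on the boundaries of the boxes from $Q_0$. The Markov property and Jensen's inequality give
\[
\EE\log Z_N\ge\sum_{\text{boxes}}E_{Q_0}\EE\log Z^{\mathfrak h}-\lambda(\beta)E_{Q_0}[\text{contacts on these boundaries}]-\frac{CN^2}{L^2}-O(N).
\]
The boxes touching $\partial\Lambda_N$ contribute $O(N)$. Consider any other box. On it, the covariance of $Q_0$ is at most a constant plus that of the massless Dirichlet field in the concentric box of side $3L$. This follows by stopping the random walk when it leaves the larger box.

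Consequently, the field obtained by drawing $\mathfrak h$ and then sampling from $\bP^{\mathfrak h}$ has variance at most $\log L+C$. Its mean number of low sites is thus at most $Ce^{-\ell}$. Also, $\mathfrak h(x)$ has bounded variance at distance at least $L/10$ from the boundary of the box. By interior estimates for harmonic functions, $\mathfrak h$ is good with probability at least $1/2$.

We always have $\log Z^{\mathfrak h}\ge\sum_x(\beta\omega_x-\lambda(\beta))\bE^{\mathfrak h}\delta_x$, and the right-hand side has mean absolute value at most $Ce^{-\ell}$. We use this bound whenever Lemma \ref{box} does not apply. If $hK\ell$ is large enough, we obtain
\[
L^2F(\beta,h)\ge\tfrac14(chK\ell M-CM)-C\ge1 .
\]
Since $L\le e^{CK}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{box}]
Let $0\le\psi\le1$ equal one on $\square_2$, vanish outside $\square_1$, and satisfy $|\nabla\psi|\le C/L$. Let $\bP'$ be the law of $\mathfrak h-\psi(\mathfrak h-u)$ plus the Dirichlet field of mass $1/R$ in the box. Its mean is at least $u$ on $\square_0$ and equals $u$ on $\square_2$.

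Let $\varrho$ be the side of a $J/2$-block. Let $\bar X(x)$ be the average of the field, against harmonic measure, on the boundary of the square of radius $\lfloor\varrho/3\rfloor$ centered at $x$. Consider the following increasing events.
\begin{enumerate}
\item There is no low site outside $\square_1$.
\item $\bar X\ge u/10$ on $\square_1$.
\item There are at most $K^4$ low sites in $\square_1$.
\item (One event for each $J$-block in $\square_1$.) Each of its $J/2$-blocks contains at most $2K$ low sites.
\end{enumerate}
The first three events have $\bP'$-probability at least $1/2$. For the first, this holds because $\mathfrak h$ is good and the mass decreases variances. For the second, $u\sim2\log R$ and $\bar X(x)$ has variance at most $(\frac12+o(1))\log R$, so a union bound applies. For the third, the mean number of low sites in $\square_1$ is at most $CMKJ^{3/2}$.

Gaussian vectors with non-negative covariances are positively associated \cite{Pi}. By Proposition \ref{massive} with $\eps$ small, all the events hold together with probability at least $\frac18e^{-c_1M/2}$. Let $G$ be the event that, in addition, there are at least $c_2K\ell M$ contacts. The second part of that proposition gives $\bP'(G)\ge e^{-CM}$.

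To return to $\bP^{\mathfrak h}$, we apply the Cauchy--Schwarz inequality once for the mass and once for the shift. The second moment of the first density is $\prod(1+z)(1+2z)^{-1/2}\le e^{CM}$, where $z=1/(R^2\mu)$ and $\mu$ runs over the eigenvalues of $-\Delta$ in the box. That of the second density is at most $e^{CM}$, since $\psi(\mathfrak h-u)$ has Dirichlet energy at most $C\ell^2$. Hence $\bP^{\mathfrak h}(G)\ge e^{-CM}$.

Let $W=\bE^{\mathfrak h}[\exp\sum_x(\beta\omega_x-\lambda(\beta))\delta_x\mid G]$, so that $\EE W=1$ and $Z^{\mathfrak h}\ge\bP^{\mathfrak h}(G)e^{c_2hK\ell M}W$. Put $\lambda_2=\lambda(2\beta)-2\lambda(\beta)$. Let $O$ be the number of common contacts of two independent copies of the field. Then
\[
\operatorname{Var}W\le e^{CM}(\bE^{\mathfrak h})^{\otimes2}\big[(e^{\lambda_2O}-1)\one_{G\times G}\big].
\]
Suppose that the common contacts meet between $4k-3$ and $4k$ of the $J/2$-blocks. Then $O\le8Kk$, and $k$ of these contacts are at mutual distances at least $\varrho$. Given the first copy, there are at most $K^{4k}$ choices for them. By the Markov property, the second copy has $\bar X\ge u/10$ and a contact at each of them with probability at most $R^{-k/30}$. Therefore
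\[
\operatorname{Var}W\le e^{CM}\sum_{k\ge1}\big(e^{8\lambda_2K}K^4R^{-1/30}\big)^k .
\]
If $C_1$ is large this tends to zero, since $M\le4\ell^2$. So $W\ge1/2$ with probability at least $1/2$.
\end{proof}

\subsection{The upper bound}

We return to $m=0$, $J=2K$ and $\Lambda=\Lambda_N$, with the notation of Sections \ref{s_large} and \ref{s_info}.

\begin{prop}\label{ub}
There is $c>0$ such that, if $K$ is large and $0<hK\ell\le c$, then $F(\beta,h)\le e^{-cK}$.
\end{prop}

Let $n=K/(4C_0)$, and let $\Psi=\sum_V(I(V)-n)_+$, where $V$ runs over the dyadic squares of side $2^{2j_0}$ in the bulk. Let $Q$ be a measure with density $e^{\Phi(\phi)}$ with respect to $\bP$, where $\Phi$ is bounded. We write $\av=N^{-2}\sum_{x\in\text{bulk}}E_Q$ and
\[
p=\av\,\delta_x,\qquad\cH=N^{-2}E_Q\Phi,\qquad\cP=N^{-2}E_Q\Psi .
\]
Thus $\cH$ is the relative entropy per site. The core of the proof is the following inequality.

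\begin{prop}\label{ineq}
For large $K$ and every such $Q$, we have $p\le CK\ell(\cH+e^{-K})+C\ell\,\cP$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{ub}]
On a square of side $r$, let $Y=2$ if $\sum\omega_x\ge\frac12\lambda'(\beta)r^{3/2}$, and $Y=0$ otherwise. Extend $Y$ to all generations by the rule \eqref{rec}. For the squares $V$ above, put $Y_V=(\sum Y-n)_+$, the sum being over the squares of generation $g_1$ in $V$.

Given $\phi$, let $\PP_\phi$ be the product measure with density $\exp\sum_x(\beta\omega_x-\lambda(\beta))\delta_x$. By Chernoff's bound, a square of side $r$ satisfies $\PP(Y=2)\le e^{-cr}$. If it is dense, it also satisfies $\PP_\phi(Y=0)\le e^{-cr}$. We fix $i$ so large that Proposition \ref{info} holds and that, on these squares,
\[
\EE e^Y-1\le4^{-2^{g_0}},\qquad\EE_\phi e^{-Y}\le e^{-I}.
\]
Now use $e^{z_+}\le1+e^z$ and $e^{-z_+}=\min(1,e^{-z})$. By induction, in generation $g$,
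\[
\EE e^Y-1\le e^{1-\gamma_g},\qquad\EE_\phi e^{-Y}\le e^{-I}.
\]
Indeed, $\gamma_g$ was chosen so that $e^{\gamma_g-1}$ exceeds the number of squares of generation $g$ in a square of the next size. In the same way, $\EE Y_V\le e^{1-n}$ and $\EE_\phi e^{-Y_V}\le e^{-(I(V)-n)_+}$. Jensen's inequality gives
\[
\EE\log Z_N\le\log\EE\big[Z_Ne^{-\sum Y_V}\big]+\sum_V\EE Y_V\le\log\bE\big[e^{h\sum\delta_x-\Psi}\big]+N^2e^{1-n}.
\]
Let $Q$ have density proportional to $e^{h\sum\delta_x-\Psi}$. The logarithm on the right equals $N^2(hp-\cP-\cH)+O(N)$. If $hK\ell$ is small, Proposition \ref{ineq} shows that $hp-\cP-\cH\le e^{-K}$.
\end{proof}

To prove Proposition \ref{ineq} we use three lemmas, whose proofs are postponed to Section \ref{s_ent}. The first transfers estimates between $\bP$ and $Q$. We write $\av_B=N^{-2}\sum_BE_Q$ for a sum over the $j$-blocks.

\begin{lm}\label{transfer}
For each $j$-block $B$, let $\Phi_B\in[0,1]$ depend only on $\cF_j$ and on the values in $B$ of the $\zeta_l$ with $l<j$. Put $\Phi_B'=\bE[\Phi_B\mid\cF_j]$. Then
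\[
\av_B\Phi_B\le2\,\av_B\Phi'_B+C\cH,\qquad\av_B\Phi'_B\le2\,\av_B\Phi_B+C\cH .
\]
\end{lm}

The second is a \textbf{Harnack inequality}: it controls the sites far above the line $2s_j$ by the sites close to it. For $g$ supported in $[0,\infty)$, put $\langle g\rangle_j=\av[e^{-2s_j-2t_j}g(t_j)]$.

\begin{lm}\label{harnack}
Let $1\le j\le K$ and $a>0$. Let $g,g'$ take values in $[0,1]$ and be supported in $[0,a]$ and $[a,\infty)$ respectively. If $\int tg'(t)dt\le D\int tg(t)dt$ with $D\ge1$, then
\[
\langle g'\rangle_j\le CD\big(\langle g\rangle_j+K\cH+e^{-2K}\big).
\]
\end{lm}

The third says that most of the relevant blocks are flat. A union bound would not suffice, because these blocks may be exponentially rare in $K$. For $|z|\le\ell$, define
\[
\varpi(t)=\min\big(1,e^{-(2+1/\ell)(t-z)}\big),\qquad\Omega_j=4^{-j}\,\av\,\varpi(t_j),\qquad\Omega_j^T=\av_B\big[\varpi(t_B);\|X_j\|_B>T\big].
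\]

\begin{lm}\label{flat}
There is $T_0$ such that, for $T\ge T_0$, large $K$ and $j_*\le j\le2j_0$,
\[
\Omega_j^T\le\sum_{1\le k\le\ell}e^{-Tk}\,\Omega_{j+k}+C\cH+e^{-2K}.
\]
The constant $C$ does not depend on $T$.
\end{lm}

\begin{proof}[Proof of Proposition \ref{ineq}]
Put $\cE=\cH+K^{-1}\cP+K^{-3}p+e^{-K}$. It suffices to show that $p\le CK\ell\,\cE$.

\emph{Step 1: a rough bound.} Given $\cF_j$, a site with $t_j\le1$ is a contact with $\bP$-probability at least $e^{-Cj}$. Lemma \ref{transfer}, applied to the proportion of contacts in each block, gives $\av\one\{t_j\le1\}\le e^{Cj}(p+\cH)$. Now apply Lemma \ref{harnack} with $g=\one_{[0,1]}$ and $g'=e^{-t/\ell}\one_{t\ge1}$. For $j_*\le j\le3j_0$ and $|z|\le\ell$ we get
\begin{equation}\label{rough}
\Omega_j\le e^{C(j+\ell)}(p+\cH+e^{-2K}).
\end{equation}

\emph{Step 2: large clusters are penalized.} Take $z=\ell$ and $T=\ell^2$. By Lemma \ref{flat} and \eqref{rough}, the $j_*$-blocks which are not $\ell^2$-flat contribute at most $4^{j_*}\Omega_{j_*}^T\le K\cE$ to $\av f(X_{j_*})$. For $j_0\le j\le2j_0$, put
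\[
\Pi_j=\av_B\one\{k_B>K\},\qquad\Xi_j=\av_B[k_B;k_B>K]\ge K\Pi_j .
\]
The event $k_B>K$ belongs to $\cF_{j_*}$. Apply Lemma \ref{transfer} at level $j_*$, to $4^{-j_*}I$ multiplied by the indicator of this event for the surrounding $j$-block. With Proposition \ref{info}, this gives
\[
\Xi_j\le2C_0\,\av_B[I(B);k_B>K]+CK\cE\le2C_0(\cP+n\Pi_j)+CK\cE .
\]
In the last inequality we used that $z\mapsto(z-n)_+$ is superadditive on $\mathbb{R}_+$. Since $2C_0n=K/2$, we conclude that
\begin{equation}\label{xi}
\Xi_j\le CK\cE,\qquad\Pi_j\le C\cE .
\end{equation}

\emph{Step 3: low blocks are rare.} From now on $z=-a_0$. Let $j_0\le j\le2j_0$. Lemma \ref{harnack}, with $g=\one_{[0,\ell]}$ and $g'=e^{-t/\ell}\one_{t\ge\ell}$, gives
\[
\Omega_j\le C\,\av_B[\varpi(t_B);t_B\le\ell]+C\cE .
\]
By Proposition \ref{kill}, Lemma \ref{transfer} and \eqref{xi}, the $T$-flat blocks contribute at most $C(T)\cE$. We bound the contribution of the others by Lemma \ref{flat}:
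\[
\Omega_j\le C(T)\cE+C\sum_{1\le k\le\ell}e^{-Tk}\,\Omega_{j+k}.
\]
Here the second constant does not depend on $T$. Let $\Omega^*$ be the maximum of $e^{-T(j-j_0)/2}\Omega_j$ over $j_0\le j\le2j_0+\ell$, and fix $T$ to be a large constant. The terms with $j\le2j_0$ are at most $C(T)\cE+\Omega^*/2$. The others are at most $\cE$, by \eqref{rough}. Hence $\Omega^*\le C\cE$.

On a $T$-flat block, $\varpi(t_B)$ is at most $e^{3T}$ times the average of $\varpi(t_j)$. Using Lemma \ref{flat} once more, we obtain, at level $j_0$,
\begin{equation}\label{om}
\av_B\,\varpi(t_B)\le C\cE .
\end{equation}

\emph{Step 4: counting the contacts.} Given $\cF_{j_*}$, the $\bP$-probability of a contact at $x$ is at most
\[
Cf(X_{j_*}(x))+Ce^{-2s_*-2t}s_*^{-1/2}e^{-t^2/4s_*}\one\{t\ge\sqrt{s_*}\},\qquad t=t_{j_*}(x).
\]
Lemma \ref{transfer}, followed by Lemma \ref{harnack} with $g=s_*^{-1/2}\one_{[0,\sqrt{s_*}]}$, gives $p\le C\,\av f(X_{j_*})+CK\cE$.

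Now let $B$ be a $j_0$-block, and write $s=s_{j_0}$. Convolving gaussian densities shows that
\[
\bE[k_B\mid\cF_{j_0}]\le Cs^{-1/2}e^{-2t_B-t_B^2/2s}.
\]
Since $s$ is of order $\ell^2$ and $e^{2a_0}=K\ell^2$, it follows that $\bE[\min(k_B,K)\mid\cF_{j_0}]\le CK\ell\,\varpi(t_B)$. By Lemma \ref{transfer}, \eqref{xi} and \eqref{om},
\[
\av f(X_{j_*})\le\Xi_{j_0}+\av_B\min(k_B,K)\le CK\ell\,\cE .\qedhere
\]
\end{proof}

\section{Measures of small entropy}\label{s_ent}

It remains to prove Lemmas \ref{transfer}, \ref{harnack} and \ref{flat}. The first follows directly from the finite range of the decomposition. For the other two, we write $Q$ as the law of a drifted brownian motion.

\subsection{Proof of Lemma \ref{transfer}}

Split the $j$-blocks into a bounded number $\chi$ of classes, in each of which the $\Phi_B$ are independent given $\cF_j$. We have $\bE[e^{\pm\Phi_B}\mid\cF_j]\le\exp((e^{\pm1}-1)\Phi_B')$. By H\"older's inequality, the variables
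\[
G_\pm=\chi^{-1}\sum_B\big(\pm\Phi_B-(e^{\pm1}-1)\Phi_B'\big)
\]
satisfy $\bE e^{G_\pm}\le1$. The entropy inequality then gives $E_QG_\pm\le N^2\cH$, which is the claim. \qed

\subsection{The drift}

Put $\sigma_J=1$ and $s_{J+1}=s_J+1$. For $u\in(s_l,s_{l+1}]$, let $\Sigma_u=C_l(A)^{1/2}/\sigma_l$. Let $\mathsf W$ be a brownian motion with one coordinate per interior site, run downwards from time $s_{J+1}$. We realize the fields as $X_j=X(s_j)$, where $X(s)=\int_s^{s_{J+1}}\Sigma_u\,d\mathsf W_u$. For $x$ in the bulk, $X(s)(x)$ has standard brownian increments on $[0,s_J]$.

The density of $Q$ is bounded above and below. By martingale representation and Girsanov's theorem \cite{Fo}, there is an adapted process $\mathsf a$ such that $\mathsf W-\int\mathsf a$ is a $Q$-brownian motion and $E_Q\int|\mathsf a_u|^2du=2N^2\cH$. Put $b_u=\Sigma_u\mathsf a_u$ and $D_j=\int_{s_j}^{s_{J+1}}b_u\,du$. Then
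\[
X_j=D_j+\sum_{l\ge j}\tilde\zeta_l .
\]
Under $Q$, the field $\tilde\zeta_l$ has the $\bP$-law of $\zeta_l$ and is independent of the evolution at times above $s_{l+1}$. Since $C_l\le C4^l$,
\begin{equation}\label{drift}
\int_0^{s_J}e^{-2u}\,\av\,b_u^2\,du\le C\cH .
\end{equation}
Moreover $\int_{s_j}^{s_{J+1}}\Sigma_u^2du=2\pi P_j(A)A^{-1}$, and $\mu^{\alpha-1}P_j(\mu)\le C4^{-(\alpha-1)j}$ for $\alpha\in\{1,2,3\}$. By Cauchy--Schwarz, $\langle D_j,A^\alpha D_j\rangle\le C4^{-(\alpha-1)j}\int|\mathsf a|^2$. The Sobolev inequality \eqref{sob} then gives
\begin{equation}\label{drift2}
\av_B\|D_j\|_B^2\le C\cH .
\end{equation}

\subsection{Proof of Lemma \ref{harnack}}

By approximation, we may assume that $g$ and $g'$ are smooth and compactly supported in $(0,\infty)$. Write $s=s_j$. For $s\le u\le K$ and $t=|y|-2u$, put
\[
v(u,y)=e^{-2u-2t}\,\one_{t>0}\int q_{u-s}(t,z)g(z)\,dz .
\]
Then $0\le v\le e^{-2u}$. By \eqref{tilt}, $v$ is space-time harmonic away from $t=0$. Let $\mathsf m(u)=\av\,v(u,X(u))$, so that $\mathsf m(s)=\langle g\rangle_j$. The It\^o--Tanaka formula gives
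\begin{equation}\label{tanaka}
|\mathsf m(s)-\mathsf m(u)-\mathsf L(u)|\le\mathsf D:=\int_s^K\av\,|b\,\partial_yv| .
\end{equation}
Here $\mathsf L(u)\ge0$ is the mean of the integral over $[s,u]$, against the local time at $t=0$, of a quantity proportional to $\int ze^{-z^2/2(u'-s)}g(z)dz$, where $u'$ is the running time. The factor of proportionality does not depend on $g$. In particular, $\mathsf m(u)\le\mathsf m(s)+\mathsf D$.

Next apply It\^o's formula to $e^{2u}v^2$, which has no local time term. Using $e^{2u}v\le1$,
\[
\int_s^Ke^{2u}\,\av(\partial_yv)^2du\le\mathsf m(s)+2\int_s^K\mathsf m(u)du+2\mathsf D\le CK(\mathsf m(s)+\mathsf D).
\]
By Cauchy--Schwarz and \eqref{drift}, $\mathsf D^2\le CK\cH(\mathsf m(s)+\mathsf D)$. Hence $\mathsf D\le\mathsf m(s)/4+CK\cH$.

Define $\mathsf m'$, $\mathsf L'$ and $\mathsf D'$ from $g'$ in the same way. The support of $g'$ lies to the right of that of $g$, and $e^{-z^2/2(u'-s)}$ is decreasing in $z$. So $\mathsf L'\le D\,\mathsf L$. Applying \eqref{tanaka} twice at $u=K$,
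\[
\mathsf m'(s)\le e^{-2K}+\mathsf L'(K)+\mathsf D'\le e^{-2K}+D(\mathsf m(s)+\mathsf D)+\mathsf D' .
\]
The bounds on $\mathsf D$ and $\mathsf D'$ finish the proof. \qed

\subsection{Proof of Lemma \ref{flat}}

We write the sum over blocks as $4^{c_0-j}$ times a sum over sites $x$, with $B$ the block of $x$. By \eqref{drift2}, the blocks with $\|D_j\|_B>1$ contribute at most $C\cH$. By \eqref{drift}, $\av|D_j-D_{j+k}|^2\le C4^{j+k}\cH$. So the sites where $|D_j-D_{j+k}|>2^kk^2$ for some $k\le\ell$ also contribute at most $C\cH$.

Consider any other site, and suppose that its block is not $T$-flat. There is then a largest $k\ge1$ for which the event
\[
E_k=\big\{\|\tilde\zeta_{j+k-1}\|_B>T/(4k^2)\big\}
\]
occurs. By Lemma \ref{facts}, $Q(E_k)\le2\exp(-cT^24^k/k^4)$. As $4^\ell=K^{\log4}$ and $\log4>1$, the indices $k>\ell$ contribute at most $e^{-2K}$.

Let $k\le\ell$, and put $S_k=\sum_{l=j}^{j+k-1}(|\tilde\zeta_l(x)|+\|\tilde\zeta_l\|_B)$. Since $k$ is maximal, $t_B\ge t_{j+k}(x)-2^kk^2-T-S_k$. Therefore
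\[
\varpi(t_B)\le\varpi(t_{j+k}(x))\exp\big(3(2^kk^2+T+S_k)\big).
\]
Under $Q$, the pair $(S_k,E_k)$ is independent of $X_{j+k}$, and $E_Qe^{6S_k}\le e^{Ck}$. By Cauchy--Schwarz, the index $k$ contributes at most
\[
\Omega_{j+k}\exp\big(Ck+3\cdot2^kk^2+3T-cT^24^k/k^4\big).
\]
For $T$ large enough, this is at most $e^{-Tk}\Omega_{j+k}$ for every $k\ge1$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{facts}}

The function $\cos^2(2^l\vartheta)$ is a polynomial of degree $2^l$ in $\mu$. So for $l<J$, $C_l$ is a polynomial of degree less than $2^{l+3}$. This gives the finite range. It also shows that in the bulk $C_l(A)$ agrees with the corresponding operator on $\mathbb{Z}^2$. Thus
\[
\sigma_l^2=(2\pi)^{-2}\int_{[-\pi,\pi]^2}C_l(\mu(\xi))\,d\xi,\qquad\mu(\xi)=m^2+4\sin^2(\xi_1/2)+4\sin^2(\xi_2/2).
\]
From the identity $P_j=(\sin(2^j\vartheta)/2^j\sin\vartheta)^8$ we get
\[
P_j\le\min\big(1,(9/4^j\mu)^4\big),\qquad1-P_j\le C4^j\mu,\qquad0\le C_l\le C4^lP_l\quad(l<J).
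\]
We also get $C_l\ge c4^l$ when $2^l\vartheta\in[1/2,1]$. These bounds imply the first statement.

If $\Lambda$ has side $N$, the normalized eigenfunctions are products of sines, and their differences of order $\alpha$ are bounded by $C\mu^{\alpha/2}/N$. There are at most $CN^2\mu$ eigenvalues below $\mu$. Hence the differences of order $\alpha\in\{1,2,3\}$ of $\zeta_l$ have variance at most $C4^{-\alpha l}$, for every $l\le J$. The same computation gives the fourth statement.

For the second statement we may take $k$ minimal. The terms $l\ge k$ have covariance at least $\sigma_l^2-C4^{k-l}$, and only boundedly many terms $l<k$ are non-zero.

Finally, let $B$ be a $j$-block and let $B^+$ be its $3$-neighbourhood. Summation by parts in both coordinates gives the Sobolev inequality
\begin{equation}\label{sob}
\|g\|_B^2\le C\sum_{\alpha=1}^34^{(\alpha-1)j}\sum_{B^+}|\nabla^\alpha g|^2 .
\end{equation}
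For $g=\zeta_l$, the right-hand side is an average of squares of gaussians of variance at most $C4^{j-l}$. The third statement follows from Jensen's inequality. \qed

\subsection{Brownian estimates}

\begin{lm}\label{bm}
\begin{enumerate}
\item For $d,d'>0$,
\[
q_\tau(d,d')=\frac{e^{-(d-d')^2/2\tau}-e^{-(d+d')^2/2\tau}}{\sqrt{2\pi\tau}}\le\frac{Cdd'}{\tau^{3/2}}\,e^{-(d-d')^2/2\tau}.
\]
The left-hand side is at least $cdd'\tau^{-3/2}$ if $d,d'\le C\sqrt\tau$. Moreover $\int q_\tau(d,z)dz\le d/\sqrt\tau$ and $\int zq_\tau(d,z)dz=d$.
\item Let $d_l$ be the position at time $s_l$ of a brownian motion killed at zero. Then $\sum_lE[e^{-d_l};\text{alive at }s_l]\le C$, for any starting point.
\item Let $0\le\nu\le C$ satisfy $\int\nu\le C$. Suppose that $\nu$ vanishes on $(\ell/20,\infty)$ and is at most $C\ell^{-2}$ on $(-\infty,-\ell/20)$. If $\ell/5\le a\le C\ell$, then for all $d,\tau\ge0$,
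\[
\int q_\tau(d,z+a)\nu(z)\,dz\le Ce^{d/2}\,\ell\,(\tau+\ell^2)^{-3/2}.
\]
\item Let $b$ be as in the proof of Proposition \ref{massive}, and let $s+\Delta\le s_J$. A brownian motion started from $d-b(s)$ at time $s$, and run towards larger times, stays above $-b$ for a time $\Delta$ with probability at most $C(1+d)/\sqrt{1+\Delta}$.
\end{enumerate}
\end{lm}

\begin{proof}
The first statement follows from the reflection principle. In the second, the Markov property bounds each term but the first by a constant times its integral over the preceding time interval. The Green function of the half-line is $2\min(d,d')$, so the total is bounded.

For the third, if $\tau\ge\ell^2$ we use $q_\tau\le Cd\ell\tau^{-3/2}$. Let $\tau<\ell^2$. If $d\ge\ell/10$, the integral is at most $C\le Ce^{d/2}\ell^{-2}$. If $d<\ell/10$, the points $z<-\ell/20$ contribute at most $C\ell^{-2}$. The other points satisfy $z+a-d\ge\ell/20$, so $q_\tau\le Cd\ell^{-2}$ there.

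For the fourth, let $\Delta_1=\min(\Delta/2,s+\ell^2)$. The function $b$ increases by at most one during the first $\Delta_1$ units of time, which settles the case $\Delta_1=\Delta/2$. Otherwise $\Delta_1\ge\ell^2$. Using $b\le C\ell$ for the remaining time, the probability is at most
\[
C\Delta^{-1/2}\int q_{\Delta_1}(d+1,z)(z+C\ell)\,dz\le C(1+d)\Delta^{-1/2}.\qedhere
\]
\end{proof}

\end{document}
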